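\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hS}{\widehat S}

\begin{document}
\title[Nonorientable and nonaspherical invariant manifolds]{Nonorientable and nonaspherical invariant manifolds of hyperbolic toral automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which closed nonorientable surfaces are homeomorphic to an invariant set of a hyperbolic toral automorphism. They are the surfaces of genus at least 5, and each of them occurs in the 4-torus. We also construct, in every even dimension at least 4, a closed invariant manifold that is not aspherical. Along the way, we obtain the complete list of closed surfaces that occur as invariant sets.
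\end{abstract}
\maketitle

\section{Introduction}

An automorphism $M$ of the torus $\T^n$ is \emph{hyperbolic} if it has no eigenvalue on the unit circle. A compact set $K\subset\T^n$ is \emph{invariant} if $M(K)=K$. We call a closed connected manifold \emph{realizable} if it is homeomorphic to an invariant set of a hyperbolic toral automorphism. Tori of dimension at least two are realizable. The problem of deciding which other manifolds are realizable goes back to Smale and Hirsch \cite{Hirsch,Band}.

Write $N_g$ for the connected sum of $g$ projective planes. Our first result solves the problem for these surfaces.

\begin{thm}\label{thm:nonor}
The surface $N_g$ is realizable if and only if $g\ge5$. For every $g\ge5$, there are a pseudo-Anosov map $f$ of $N_g$, a hyperbolic automorphism $M$ of $\T^4$ and a topological embedding $h:N_g\to\T^4$ with $h\circ f=M\circ h$.
\end{thm}

The orientable surfaces are an easy special case of our construction, so we get the full answer in dimension two.

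\begin{cor}\label{cor:surfaces}
A closed surface other than the torus is realizable if and only if its first Betti number is at least $4$. In that case, the smallest torus in which it can be realized is $\T^4$.
\end{cor}

Products of tori and of these surfaces are realizable, and they are all aspherical. Our second result shows that the list does not end with them, even up to finite covers and homotopy equivalence. Recall that a group has \emph{type $F_r$} if it has a classifying space with finite $r$-skeleton.

\begin{thm}\label{thm:nonasph}
For every $r\ge2$, there is a realizable closed manifold of dimension $2r$ whose fundamental group has type $F_r$ but not type $F_{r+1}$. In particular, this manifold is not aspherical.
\end{thm}

\subsection*{Previous results}

Hirsch \cite{Hirsch} found the first restrictions on the topology of invariant sets. The nonexistence part of Theorem~\ref{thm:nonor} is an argument in his spirit, and our contribution is the existence part. Franks \cite{Franks77} and Ma\~n\'e \cite{Mane} showed that an invariant set containing a $C^2$ arc, respectively a rectifiable arc, contains a coset of a subtorus. On the other hand, Hancock \cite{Hancock} and Przytycki \cite{Przytycki} constructed irregular invariant sets of intermediate dimensions.

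The work closest to ours is that of Fathi \cite{Fathi}. He used the semiconjugacy of Franks \cite{Franks70} to map certain pseudo-Anosov maps with orientable foliations onto invariant sets, and proved local injectivity away from the singularities. Band \cite{Band} found a class of examples in which local injectivity fails at the singularities. Barge and Kwapisz \cite{BK} proved injectivity almost everywhere for hyperbolic pseudo-Anosov maps, and Kenyon \cite{Kenyon} constructed almost everywhere injective semiconjugacies onto the whole torus. These papers concern orientable surfaces and do not produce embeddings. They leave open Smale's question whether any connected invariant manifold of positive dimension differs from a subtorus. Each of our theorems implies that the answer is yes.

\subsection*{Systems of annuli}

Our starting point is the construction of Liechti and Strenner \cite{LS}. They assemble a surface, orientable or not, from a symmetric system of annuli, twist along the annuli, and read off the dynamics from a small matrix. Their maps have powers coming from Penner's construction \cite{Penner}, and their stretch factors have no Galois conjugates on the unit circle (see also \cite{SS}). This is the kind of spectrum that a hyperbolic automorphism needs.

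We lay out such a system of annuli inside a torus, so that the twists are bounded perturbations of linear shears. The cycle of six annuli $\Sigma_3$ of \cite[Section 3]{LS} can be laid out in this way, and it leads to Theorem~\ref{thm:nonasph}.

The nonorientable case has two additional difficulties. First, we work with two filling multicurves, and Penner's sign condition for two multicurves forces orientability. Our twists therefore violate that condition, and their product is only isotopic to a pseudo-Anosov map. We compare the two maps by Handel's shadowing theorem \cite{Handel}. Second, our surfaces lie locally in a product of two graphs, whereas by a theorem of Cauty \cite{Cauty}, $N_g$ embeds in such a product only for $g\ge6$. To reach genus 5, we embed an abelian cover in a product and divide by a lattice that is not a product. For embeddings of surfaces in products of graphs, including the model for our genus two surface, see \cite{KKS}.

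\subsection*{Questions}

Taking products with automorphisms of $\T^2$ and $\T^3$, one realizes $N_5$ in $\T^n$ for $n=4$ and all $n\ge6$. One dimension is left.

\begin{que}
Is some nonorientable surface realizable in $\T^5$?
\end{que}

The examples of \cite{LS} suggest a second question.

\begin{que}
Can the map $f$ in Theorem~\ref{thm:nonor} have an orientable invariant foliation, if tori of any dimension are allowed?
\end{que}

\subsection*{Outline of the paper}

In Section~\ref{sec:twists}, we define admissible surfaces and their twist maps. Sections~\ref{sec:nonor} and~\ref{sec:cycle} contain the examples for Theorems~\ref{thm:nonor} and~\ref{thm:nonasph}. In Section~\ref{sec:restrictions}, we rule out the surfaces with small first Betti number. In Section~\ref{sec:elimination}, we prove that every admissible surface is realizable and deduce the main results.

\section{Construction of pseudo-Anosov maps from periodic surfaces}
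\label{sec:twists}

\subsection{The surfaces}

Let $X,Y\subset\R^m$ be embedded graphs with straight edges and rational vertices, such that every bounded set meets finitely many edges. Let $\Lambda\subset\Q^m\times\Q^m$ be a lattice of rank $2m$ whose two projections act on $X$ and $Y$ by translations. A \emph{square} is the product of a closed edge of $X$ and a closed edge of $Y$. A \emph{periodic surface} is a connected $\Lambda$-invariant union of squares $\hS\subset X\times Y$ that is a surface without boundary. The quotient $S=\hS/\Lambda$ is a closed surface.

The \emph{degree} of a vertex of $\hS$ is the number of squares containing it. It is even and at least 4, since the link is a cycle in a complete bipartite graph.

For an edge $e$ of $Y$, the \emph{slice} $X_e$ is the union of the edges $e'$ of $X$ with $e'\times e\subset\hS$. It is a 1-manifold. For each component $\ell$ of $X_e$, we call $\ell\times e$ a \emph{horizontal strip}. Slices $Y_e$ and vertical strips are defined symmetrically. A \emph{line} is a subgraph homeomorphic to $\R$.

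We say that $\hS$ and $S$ are \emph{admissible} if the following conditions hold, and also hold with $X$ and $Y$ exchanged, for a matrix $P'$ in place of $P$.
\begin{itemize}
\item[(A1)] There is $P\in\mathrm{GL}_m(\Q)$ such that for every oriented edge $e$ of $Y$, with vector $\vec e$, each component of $X_e$ is a line invariant under translation by a positive rational multiple of $P\vec e$. We orient these lines towards $P\vec e$.
\item[(A2)] Each boundary component of each horizontal strip contains a vertex of degree greater than 4.
\item[(A3)] Let $e\ne e'$ be edges oriented away from a common vertex of $Y$, and let $\ell\subset X_e$ and $\ell'\subset X_{e'}$ be lines. If a positively oriented arc of $\ell$ and a positively oriented arc of $\ell'$ have the same initial point and the same terminal point, then they coincide.
\end{itemize}
Condition (A3) is not affected by reversing all the lines at once. For the rest of this section, $S$ is admissible.

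\subsection{The curves}

By (A1), the interior of each strip projects to an open annulus in $S$. Let $S'$ be $S$ if $S$ is orientable, and its orientation double cover otherwise. Denote by $\mathcal A$ and $\mathcal B$ the sets of cores of the horizontal and vertical annuli in $S'$.

\begin{lemma}\label{lem:fill}
We have $\chi(S)<0$. Each of $\mathcal A$ and $\mathcal B$ consists of disjoint, essential, pairwise nonisotopic curves. The two multicurves are in minimal position and fill $S'$.
\end{lemma}
\begin{proof}
Declare every square to be a unit square. This gives $S'$ the flat structure of a holomorphic quadratic differential, whose zeros are the vertices of degree greater than 4. By (A2), there are zeros, and our annuli are exactly the maximal horizontal and vertical cylinders. The statements are standard properties of the cores of two transverse cylinder decompositions.
\end{proof}

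\subsection{The mapping classes}

There are finitely many $\Lambda$-orbits of vertices and strips. After multiplying $P$ by a positive integer, we may therefore assume that $(Pv,0)\in\Lambda$ for all vertices $v$ of $Y$, and that $P\vec e$ preserves each line of $X_e$.

Fix an integer $\nu\ge1$. For a strip $\ell\times[v,v']$, let $\varphi^s$ be the constant speed flow along $\ell$ for which $\varphi^1$ is the translation by $P(v'-v)$. On this strip, put
\[
T(x,y)=\bigl(\varphi^{\nu t}(x)+\nu Pv,\;y\bigr),\qquad y=(1-t)v+tv'.
\]
Exchanging $v$ and $v'$ gives the same map. Over a vertex $v$, it is the translation by $(\nu Pv,0)$. Hence $T$ is a homeomorphism of $\hS$. The shear $U(x,y)=(x+\nu Py,y)$ preserves $\Lambda$, and
\begin{equation}\label{eq:shear}
T(p+\lambda)=T(p)+U\lambda\quad(\lambda\in\Lambda),\qquad |T(p)-Up|\le C.
\end{equation}
The constant $C$ is \emph{independent of $\nu$}, because $\varphi^s(x)-x-sP(v'-v)$ is periodic in $s$.

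In the same way, we define $T'$ along the vertical strips, with the shear $U'(x,y)=(x,y+\nu P'x)$. We enlarge $C$ so that it works for $T'$ too. Set
\[
\widehat F=T'\circ T,\qquad M=U'U.
\]
Then $M$ is an automorphism of the torus $\R^{2m}/\Lambda$, and $\widehat F$ descends to a homeomorphism $F$ of $S$.

\begin{proposition}\label{prop:pA}
For $\nu\ge5$, the map $F$ is isotopic to a pseudo-Anosov map.
\end{proposition}
\begin{proof}
On $S'$, the map $T$ induces a multitwist $\prod_{\alpha\in\mathcal A}T_\alpha^{n_\alpha}$ with $|n_\alpha|\ge\nu$. Ivanov's inequality \cite[Lemma 4.2]{Ivanov}, which allows exponents of both signs, states that
\[
i(T\gamma,\beta)+i(\gamma,\beta)\ge\sum_{\alpha\in\mathcal A}(|n_\alpha|-2)\,i(\gamma,\alpha)\,i(\alpha,\beta)
\]
for essential simple closed curves $\gamma,\beta$. Every $\alpha\in\mathcal A$ meets $\mathcal B$, so summing over $\beta\in\mathcal B$ gives $i(T\gamma,\mathcal B)+i(\gamma,\mathcal B)\ge(\nu-2)\,i(\gamma,\mathcal A)$. Also $i(T\gamma,\mathcal A)=i(\gamma,\mathcal A)$. The symmetric statements hold for $T'$. Thus the numbers $m_{2n}=i(F^n\gamma,\mathcal A)$ and $m_{2n-1}=i(F^n\gamma,\mathcal B)$ satisfy
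\[
m_{j-1}+m_{j+1}\ge(\nu-2)m_j\ge3m_j.
\]
If the isotopy class of $\gamma$ were periodic, the largest $m_j$ would be zero, contradicting Lemma~\ref{lem:fill}. So there is no periodic curve on $S'$, and hence none on $S$. We conclude by the Nielsen--Thurston classification, which holds on nonorientable surfaces as well \cite{Thurston,Wu}.
\end{proof}

\begin{proposition}\label{prop:close}
Let $\eta>0$. For all sufficiently large $\nu$, the automorphism $M$ is hyperbolic and the following holds. If $p,q\in\hS$ and the sequence $(\widehat F^np-\widehat F^nq)_{n\in\Z}$ is bounded, then
\[
|\widehat F^np-\widehat F^nq|<\eta\quad\text{and}\quad|T\widehat F^np-T\widehat F^nq|<\eta\qquad\text{for all }n\in\Z.
\]
\end{proposition}
\begin{proof}
Write $\widehat F^np-\widehat F^nq=(d_{2n-1},d_{2n})$. Since $T$ preserves $y$ and $T'$ preserves $x$, we have $T\widehat F^np-T\widehat F^nq=(d_{2n+1},d_{2n})$. Let $P_j=P$ for even $j$ and $P_j=P'$ for odd $j$. By \eqref{eq:shear},
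\[
|d_{j+1}-d_{j-1}-\nu P_jd_j|\le2C.
\]
Choose $\kappa>0$ with $|P_jz|\ge\kappa|z|$ for all $z$. Then $D=\sup|d_j|$ satisfies $\nu\kappa D\le2D+2C$, so $D\le2C/(\nu\kappa-2)$ once $\nu\kappa>2$. The same computation with $C=0$ shows that no nonzero vector has a bounded $M$-orbit. Hence $M$ is hyperbolic.
\end{proof}

\section{Admissible nonorientable surfaces in the 4-torus}
\label{sec:nonor}

In this section $m=2$. Sums of subgraphs and of sets of squares are taken mod~2.

\subsection{The graphs}

Put
\[
\eps_0=(0,-2),\qquad\eps_1=(1,1),\qquad\eps_2=(-1,1),
\]
so that $\eps_0+\eps_1+\eps_2=0$. An edge parallel to $\eps_i$ has \emph{color} $i$. A \emph{net} is a connected trivalent graph in $\R^2$, as in Section~\ref{sec:twists}, with one edge of each color at each vertex. A vertex is \emph{convex} if its three outgoing edges are all positive multiples of the $\eps_i$, or all negative multiples.

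The basic net is the \emph{honeycomb} $H$. Its edges are the segments $[l,l+\eps_i]$, where $l$ runs through the lattice $L$ generated by the $\eps_i-\eps_j$. The points of $L$ are its black vertices, and the other vertices are white. In a colored graph, the components of the union of the edges of colors different from $i$ are the \emph{zigzags of type $i$}. In $H$, two zigzags of different types meet in exactly one edge. We call the zigzags of type 0 \emph{rows}, and the edges between them \emph{rungs}.

To \emph{truncate} a vertex of a colored graph, we replace it by a triangle $z_0z_1z_2$. The old edge of color $i$, now called a \emph{leg}, ends at $z_i$, and the side opposite to $z_i$ gets color $i$. For $\{i,j,k\}=\{0,1,2\}$, the zigzag of type $i$ passes through the triangle along $z_jz_iz_k$.

For $d\ge1$, let $H_d$ denote $H$ together with the lattice generated by $(2,0)$ and $d(1,3)$. Let $H_d^\triangle$ be obtained by truncating all white vertices in every $d$-th row. Modulo their lattices, these graphs have $2d$ and $2d+2$ vertices.

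\begin{lemma}
The graph $H_d^\triangle$ can be drawn as a net, arbitrarily close to $H_d$ on a fundamental domain, so that all vertices outside the triangles are convex.
\end{lemma}
\begin{proof}
Take a small rational $\rho>0$. Draw the triangles with $z_{i+1}-z_{i+2}=\rho\eps_i$, indices mod 3, and keep the vectors of the legs and rungs. A truncated row then has period $(1+\rho)\eps_1-(1-\rho)\eps_2$. Give the other rows the same period by using the edge vectors $(1+\rho)\eps_1$ and $(1-\rho)\eps_2$. The rows now fit together periodically.

For small $\rho$, crossings could only occur among the three legs of one triangle. They lie on the rays from $z_i$ in the directions $-\eps_i$. These rays run along the sides of the larger triangle whose sides have midpoints $z_0,z_1,z_2$. By the affine symmetry of order three, each corner of the larger triangle lies on exactly one ray. Hence the rays are disjoint, and they meet the small triangle only at its corners.
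\end{proof}

\subsection{Testing admissibility}

Let $X$ and $Y$ be nets and let $\hS$ be a $\Lambda$-invariant union of squares. For a vertex $v$ of $Y$, let $X_v$ be the union of the slices over the three edges at $v$.

\begin{lemma}\label{lem:nets}
Suppose that the following conditions hold, also with $X$ and $Y$ exchanged.
\begin{itemize}
\item[(N1)] The slices over the three edges at any vertex of $Y$ add up to zero.
\item[(N2)] There are pairwise independent $u_0,u_1,u_2\in\Q^2$ such that every slice over an edge of color $i$ is a nonempty disjoint union of lines, each invariant under a nonzero rational multiple of $u_i$.
\end{itemize}
Then $\hS$ is a periodic surface satisfying \emph{(A1)} and \emph{(A2)}. Moreover, $-2\chi(S)$ is the number of $\Lambda$-orbits of pairs $(w,v)$ such that $w$ is a trivalent vertex of $X_v$.
\end{lemma}
\begin{proof}
By (N1), every edge of $\hS$ lies in exactly two squares. The link of a vertex is thus a 2-regular subgraph of $K_{3,3}$, that is, a single cycle of length 4 or 6. So $\hS$ is a surface. Two periodic lines in the plane with independent periods meet, so each $X_v$ is connected. As $Y$ is connected and all slices are nonempty, $\hS$ is connected.

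Rescale the $u_i$ so that $u_0+u_1+u_2=0$. Then $P\eps_i=u_i$ defines a matrix as in (A1). If all vertices on a boundary line of a strip had degree 4, then the whole line would also bound a strip over an edge of another color. This contradicts (N2) and proves (A2). Finally, $\chi(S)$ is the sum of $1-\deg/4$ over the vertices of $S$, and $(w,v)$ has degree 6 exactly when $w$ is trivalent in $X_v$.
\end{proof}

At a convex vertex, the orientations in (A3) are therefore characterized, up to a common reversal, by the following property: the directions of the three families of lines satisfy a linear relation with positive coefficients.

\begin{lemma}\label{lem:bigons}
In the situation of Lemma~\ref{lem:nets}, condition \emph{(A3)} holds at $v$ in each of the following cases.
\begin{itemize}
\item[(i)] Any two lines from different slices at $v$ have connected intersection.
\item[(ii)] The vertex $v$ is convex, $X_v$ is a subdivision of a honeycomb in which a periodic set of pairwise nonadjacent vertices is truncated, and the three slices are the three families of zigzags.
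\end{itemize}
\end{lemma}
\begin{proof}
Case (i) is clear. In case (ii), orient the zigzags so that every edge outside the triangles is traversed in both directions. On a quotient torus, the three oriented families then add up to a cycle supported on the triangles, which is null-homologous. So these are the orientations in (A3), up to a common reversal.

Two zigzags of different types share one edge of the honeycomb, say of color $k$. They meet nowhere else unless this edge is a leg. In that case, one of them passes through $z_j,z_i,z_k$ and then along the leg. The other one arrives along the leg and passes through $z_k,z_j,z_i$. Their intersection has two components, the leg and the side $z_jz_i$, and they visit these in opposite orders. Hence the endpoints of two arcs as in (A3) lie in one component, and the arcs coincide.
\end{proof}

\subsection{The first family of surfaces}

Let $(X,Y)$ be one of the pairs in the table below, and let $\Lambda$ be the product of their lattices. Write $X^i$ for the union of the edges of color $i$, and $\Delta_X$ for the union of the triangles, which may be empty. Define
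\[
\hS=\sum_{i\ne j}X^i\times Y^j+\Delta_X\times\Delta_Y.
\]

\begin{proposition}\label{prop:first}
For every $d\ge1$, the surface $S$ is admissible and has the following type.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|c|c|c}
$X$ & $Y$ & $\chi(S)$ & $S$\\\hline
$H_d$ & $H_1$ & $-2d$ & orientable of genus $d+1$\\
$H_d^\triangle$ & $H_1$ & $-2d-2$ & $N_{2d+4}$\\
$H_d^\triangle$ & $H_1^\triangle$ & $-4d-1$ & $N_{4d+3}$
\end{tabular}
\end{center}
\end{proposition}
\begin{proof}
Let $Z_i$ be the union of the zigzags of type $i$ in $X$. The slice over an edge $e$ of color $i$ is $Z_i$ if $e\not\subset\Delta_Y$, and $Z_i+\Delta_X$ otherwise. The second set arises from the first by replacing each passage $z_jz_iz_k$ by the shortcut $z_jz_k$. This gives (N2). Condition (N1) holds since $Z_0+Z_1+Z_2=0$ and each vertex of $Y$ lies on zero or two edges of $\Delta_Y$.

At a vertex $v\notin\Delta_Y$, Lemma~\ref{lem:bigons}(ii) applies. At a corner of $\Delta_Y$, the slices are $Z_i$, $Z_j+\Delta_X$ and $Z_k+\Delta_X$ for some $i$. They pass through a triangle of $X$ along $z_jz_iz_k$, $z_iz_k$ and $z_iz_j$. The intersection of two of their lines is an edge of the honeycomb, possibly extended by an adjacent side of a triangle. So Lemma~\ref{lem:bigons}(i) applies. The same arguments work with $X$ and $Y$ exchanged, and $S$ is admissible.

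For $v\notin\Delta_Y$, we have $X_v=X$. For a corner $v$, each triangle of $X$ contributes just one trivalent vertex to $X_v$, namely $z_i$. The three counts in Lemma~\ref{lem:nets} are therefore $2\cdot2d$, $2(2d+2)$ and $(2d+2)+3\cdot2d$.

In the first case, orient all edges from black to white. Give the squares of $X^i\times Y^{i+1}$ the product orientation, and those of $X^i\times Y^{i-1}$ the opposite one. This orients $S$. In the third case, $\chi(S)$ is odd, so $S$ is nonorientable.

In the second case, consider the product of a triangle of $X$ with a vertex of $Y$. Along an edge of color $i$, the two sides of this loop lie over the edges of $Y$ with the two other colors. When the loop passes from color $i$ to color $j$, the side over the third color continues over that color. As the loop runs through the colors $0,1,2,0$, its ordered pair of sides runs through $(1,2)$, $(0,2)$, $(0,1)$, $(2,1)$. So the loop is one-sided.
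\end{proof}

\subsection{The second family of surfaces}

It remains to construct $N_{4k+5}$ for $k\ge0$. We take $Y=H$. The graph $H/2L$ has eight vertices and its zigzags are 4-cycles. It is the edge graph of a cube, and the zigzags bound the six faces. Denote the two zigzags of type 0 by $A_0,A_1$, those of type 1 by $B_0,B_1$, and those of type 2 by $C_0,C_1$. Subscripts are read mod 2, and we use the same letters for the preimages in $H$. The sum of all six is zero. The translation by $\eps_0-\eps_1$ changes the subscripts of $A$ and $B$ and fixes those of $C$. The translation by $\eps_0-\eps_2$ changes those of $A$ and $C$ and fixes those of $B$.

The net $X$ is a stack of rows of two kinds. Each row has vertices $p_n,q_n$ for $n\in\Z$, with $p_{n+1}=p_n+(2,0)$.
\begin{itemize}
\item In a \emph{convex row}, $p_n$ is joined to $q_n=p_n+\eps_1$ and to $q_{n-1}=p_n+\eps_2$.
\item In a \emph{reentrant row}, $p_n$ is joined to $q_n=p_n-\eps_1$ and to $q_{n+1}=p_n-\eps_2$.
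\end{itemize}
A vertical rung of length 3 leads up from $q_n$ to the vertex $p_n$ of the next row. Each convex row is followed by $2k$ reentrant rows, and then by the next convex row. The rows are disjoint graphs of functions, so $X$ is embedded.

Number the convex rows by $j\in\Z$. Let $\tau$ be the vector from $p_0$ in one convex row to $p_0$ in the next. Let $\Lambda$ be generated by
\[
\{0\}\times2L,\qquad\bigl((2,0),\,\eps_0-\eps_1\bigr),\qquad(\tau,\,\eps_0-\eps_2).
\]
Every edge $e$ of $X$ has exactly one endpoint of the form $p_n$. We define $\hS$ by prescribing the slices $Y_e$ over the three edges at $p_n$.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|c|c|c}
row & color 0 & color 1 & color 2\\\hline
convex row $j$ & $B_n+C_j$ & $C_j+A_{n+j}$ & $A_{n+j}+B_n$\\
the next $2k$ rows & $B_n+C_{j+1}$ & $B_n$ & $C_{j+1}$
\end{tabular}
\end{center}
This set of squares is $\Lambda$-invariant.

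\begin{lemma}\label{lem:vertical}
The slices $Y_e$ satisfy \emph{(N1)}, \emph{(N2)} and \emph{(A3)}.
\end{lemma}
\begin{proof}
At the vertices $p_n$, and at the vertices $q_n$ of reentrant rows, the three slices are those in one line of the table. At the vertex $q_n$ of convex row $j$, they are
\begin{equation}\label{eq:three}
B_n+C_{j+1},\qquad C_j+A_{n+j},\qquad A_{n+j+1}+B_{n+1}.
\end{equation}
In all cases the sum is zero.

Orient a cycle $B$ and a cycle $C$ so that their classes in $2L$ are $2(\eps_2-\eps_0)$ and $2(\eps_0-\eps_1)$. They traverse their common edge in opposite directions. So $B+C$ is a simple cycle of class $2(\eps_2-\eps_1)$, which is the class of a cycle $A$. The same holds with the letters permuted, and (N2) follows.

Let $w$ be a vertex of $X$. If $w$ lies in a reentrant row, then $Y_w/2L$ is the union of the boundaries of two adjacent faces of the cube, which is a theta graph. The cycles \eqref{eq:three} bound three pairs of faces that tile the surface of the cube. Their union is the edge graph with three disjoint edges removed, again a theta graph. In both cases the three slices come from the three cycles of the theta graph. By (N2), $Y_w$ is its universal abelian cover, a subdivided honeycomb. So Lemma~\ref{lem:bigons}(i) applies.

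The remaining vertices are the $p_n$ in convex rows, and they are convex. Here $Y_w/2L$ is the union of the boundaries of the three faces at a corner of the cube. It consists of three edges joining this corner to alternate vertices of a hexagon. The colors along the hexagon repeat with period three, so it lifts to closed hexagons in $H$. Collapsing it gives a theta graph. Each slice uses two of the three edges and takes the long way around the hexagon. Thus the hexagons are subdivided triangles as in Lemma~\ref{lem:bigons}(ii).
\end{proof}

\begin{lemma}\label{lem:horizontal}
The slices $X_e$ satisfy \emph{(N1)}, \emph{(N2)} and \emph{(A3)}.
\end{lemma}
\begin{proof}
Let $v$ be a vertex of $Y$. After a translation from $\Lambda$, it lies on $A_s$, $B_0$ and $C_0$, where $s\in\{0,1\}$. Label an edge $e$ of $X$ by $a$, $b$ or $c$ if $Y_e$ passes through $v$ and omits the edge at $v$ of color 0, 1 or 2, respectively. If $Y_e$ avoids $v$, leave $e$ unlabeled. The three slices at $v$ are the subgraphs with labels $bc$, $ca$ and $ab$. This proves (N1).

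The cycles $A_s,B_0,C_0$ give the labels $a,b,c$. The sum of two of them gives the third label, and the other three faces avoid $v$. Call convex row $j$ a row of type I if $j$ is odd, and of type III if $j$ is even. The reentrant rows following them have types II and IV, respectively. The labels of the edges at $p_n$ are as follows, where each pair lists the cases $n$ even and $n$ odd.
\begin{center}
\begin{tabular}{l|c|c|c}
type & color 0 & color 1 & color 2\\\hline
I, $s=0$ & $(b,-)$ & $(-,a)$ & $(b,a)$\\
I, $s=1$ & $(b,-)$ & $(a,-)$ & $(c,-)$\\
II & $(a,c)$ & $(b,-)$ & $(c,c)$\\
III, $s=0$ & $(a,c)$ & $(b,c)$ & $(c,-)$\\
III, $s=1$ & $(a,c)$ & $(c,b)$ & $(b,a)$\\
IV & $(b,-)$ & $(b,-)$ & $(-,-)$
\end{tabular}
\end{center}
Hence the three slices meet the rows in the following paths. Here $n$ runs through the even integers and $i$ through all integers. Each path continues downwards along a rung at an endpoint $p$, and upwards at an endpoint $q$.
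\begin{center}
\begin{tabular}{l|l|l|l}
type & $ab$ & $bc$ & $ca$\\\hline
I, $s=0$ & $p_nq_{n-1}p_{n-1}q_{n-2}$ & $p_nq_{n-1}$ & $q_np_{n+1}q_{n+1}$\\
I, $s=1$ & $p_nq_n$ & $p_nq_{n-1}$ & $q_{n-1}p_nq_n$\\
II & $p_nq_n$ & $p_{n-1}q_np_nq_{n+1}$ & $p_iq_{i+1}$\\
III, $s=0$ & $p_nq_n$ & $p_{n-1}q_{n-1}p_nq_n$ & $p_{n-1}q_{n-1}p_n$\\
III, $s=1$ & $p_nq_{n-1}p_{n-1}q_{n-2}$ & $p_{n-1}q_{n-1}p_nq_n$ & $p_nq_np_{n+1}$\\
IV & $p_nq_n$ & $p_nq_n$ & none
\end{tabular}
\end{center}

The $ab$-slice and the $bc$-slice consist of lines that cross each level of rungs exactly once. Going up through the types I--IV changes the index by $-2$ on an $ab$-line, and by $-1+4k+1=4k$ on a $bc$-line. Their upward periods are therefore
\[
u_{ab}=2\tau-(4,0),\qquad u_{bc}=2\tau+(8k,0).
\]

Call the part of $X$ from a row of type I to the next row of type III a \emph{band}. In a band, the $ca$-slice contains, for each $i\in\Z$, a \emph{strand} from $q_i$ in the bottom row to $p_{i+2k}$ in the top row. Since $2k$ is even, the last column shows that consecutive strands are joined alternately at the bottom and at the top. So the band contains a single $ca$-line, which visits the strands in the order of their indices and has period $u_{ca}=(4,0)$. The three periods are pairwise independent and do not depend on $s$. This proves (N2).

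The vertex $v$ is convex, and
\[
u_{ab}+(-u_{bc})+(2k+1)u_{ca}=0.
\]
To check (A3), we may thus orient the $ab$-lines upwards, the $bc$-lines downwards and the $ca$-lines to the right. Positive arcs of an $ab$-line and a $bc$-line with the same initial and terminal points must lie within one row. Since a row is a path, they coincide.

Finally, let $\ell$ be an $ab$-line or a $bc$-line, and let $\ell'$ be the $ca$-line of a band. Along $\ell$, consecutive components of $\ell\cap\ell'$ are joined by arcs with label $b$ inside the band. These arcs are edges $p_nq_n$ in rows of type II or, for $s=1$, paths $p_nq_{n-1}p_{n-1}$ in the row of type III. By the table, $\ell$ traverses each of them starting from $p_n$, hence from one strand to the preceding strand. So $\ell$ and $\ell'$ visit the components of their intersection in opposite orders, and (A3) follows.
\end{proof}

\begin{proposition}\label{prop:second}
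The surface $S$ is admissible and homeomorphic to $N_{4k+5}$.
\end{proposition}
\begin{proof}
Admissibility follows from Lemmas~\ref{lem:nets}, \ref{lem:vertical} and~\ref{lem:horizontal}. Up to $\Lambda$, the net $X$ has $4k+2$ vertices $w$. By the proof of Lemma~\ref{lem:vertical}, one of the graphs $Y_w/2L$ has four trivalent vertices and the others have two. Hence $-2\chi(S)=8k+6$, and $\chi(S)=-4k-3$ is odd.
\end{proof}

\section{Nonaspherical manifolds from a cycle of annuli}
\label{sec:cycle}

\subsection{The surface}

Let $X=Y$ be the standard cubical grid in $\R^3$, with basis vectors $e_i$ indexed mod 3. Put $x_i=(e_i,0)$ and $y_i=(0,e_i)$. Call a point of $\Z^6$ even or odd according to its coordinate sum, and let $\Lambda$ be the lattice of even points. Let $\widehat\Sigma$ be the union of the squares
\[
z+[0,1]x_i+[0,1]y_i\quad(z\text{ even}),\qquad z+[0,1]x_{i+1}+[0,1]y_i\quad(z\text{ odd}).
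\]

\begin{proposition}\label{prop:cycle}
The quotient $\Sigma=\widehat\Sigma/\Lambda$ is an admissible surface, with $Pe_i=e_i+e_{i+1}$ and $P'e_i=e_i+e_{i-1}$.
\end{proposition}
\begin{proof}
The link of an even vertex runs through $x_i,y_i,-x_{i+1},-y_{i+1},x_{i+2},\dots$, and the link of an odd vertex through $x_{i+1},y_i,-x_i,-y_{i-1},x_{i-1},\dots$. Both are single cycles of length 12. So $\widehat\Sigma$ is a surface satisfying (A2). It is connected, as it contains all edges of the grid in $\R^6$.

The slice over an edge parallel to $e_i$ consists of staircases with alternating steps $e_i$ and $e_{i+1}$. Since $\det P=2$, this gives (A1).

Consider two arcs as in (A3). If the two edges of $Y$ have directions $e_i$ and $-e_j$, then the coordinate sum increases along one arc and decreases along the other, so both are points. Otherwise the directions are $\pm e_i$ and $\pm e_j$, with equal signs and $i\ne j$. The common displacement of the arcs lies in two different coordinate planes, hence on a coordinate axis. As the arcs are monotone in every coordinate, they are the same straight segment. The vertical strips are treated in the same way.
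\end{proof}

The surface $\Sigma$ has three horizontal and three vertical annuli, each made of two squares, and they are chained in a cycle. It is the orientable surface of genus 3 obtained by capping off the surface $\Sigma_3$ of \cite{LS}.

\subsection{The mapping classes}

Let $\Lambda_0\subset\Z^2$ be the lattice of points with even coordinate sum, and let $E=\R^2/\Lambda_0$. Adding up the coordinates in each factor of $\R^3\times\R^3$ defines a map $\pi:\Sigma\to E$. It is a branched cover of degree 3, ramified at the two vertices. It is surjective on fundamental groups, because $\widehat\Sigma$ is connected and $\Lambda$ maps onto $\Lambda_0$.

The matrices $P$ and $P'$ need no rescaling in the definition of $F$, and we have
\begin{equation}\label{eq:cover}
\pi\circ F=M_0\circ\pi,\qquad M_0=\begin{pmatrix}1&0\\2\nu&1\end{pmatrix}\begin{pmatrix}1&2\nu\\0&1\end{pmatrix}.
\end{equation}
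So in this example $F$ itself is pseudo-Anosov.

\subsection{The manifolds}

Let $o\in E$ be the class of $(\frac12,\frac12)$. For $r\ge2$, define
\[
V_r=\{(p_0,\dots,p_r)\in\Sigma^{r+1}:\pi(p_0)+\dots+\pi(p_r)=o\}.
\]
Manifolds of this form were introduced by Dimca, Papadima and Suciu \cite{DPS}. We use the following version of their theorem, due to Llosa Isenrich \cite{LI}. Let $\pi_1,\dots,\pi_n$, with $n\ge3$, be branched covers of an elliptic curve by closed Riemann surfaces of genus at least 2. Suppose that their sum, defined on the product of these surfaces, is surjective on fundamental groups. Then its generic fiber is connected, and its fundamental group has type $F_{n-1}$ but not type $F_n$.

\begin{proposition}\label{prop:fiber}
The set $V_r$ is a closed connected $2r$-manifold whose fundamental group has type $F_r$ but not type $F_{r+1}$. For even $\nu$, it is invariant under $F\times\dots\times F$.
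\end{proposition}
\begin{proof}
Pull back the complex structure of $E$ to $\Sigma$. A point of $\Sigma^{r+1}$ is critical for the sum map only if all of its coordinates are vertices. Hence the critical values lie in $\Z^2/\Lambda_0$, and $o$ is a regular value. All regular fibers are diffeomorphic, so the quoted theorem applies to $V_r$. For even $\nu$, both factors of $M_0$ fix $o$. The invariance follows from \eqref{eq:cover}.
\end{proof}

\section{Restrictions on invariant surfaces}
\label{sec:restrictions}

\begin{lemma}\label{lem:small}
If $n\le3$ and a closed surface $K$ is invariant under a hyperbolic automorphism $M$ of $\T^n$, then $K=\T^n=\T^2$.
\end{lemma}
\begin{proof}
Suppose that $K\ne\T^n$. After replacing $M$ by its inverse if necessary, the stable subspace has codimension one. Applying powers of $M^{-1}$ to a ball in the complement of $K$, we find arbitrarily large round stable disks disjoint from $K$. The stable subspace projects to a dense subgroup of $\T^n$, so these disks become arbitrarily dense.

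Thus in a small box, the product of a stable disk and an unstable interval, $K$ misses the stable plaques over a dense subset of the interval. A connected subset of $K$ in the box therefore lies in one plaque. It follows that $K$ is covered by finitely many relatively open sets, each contained in a stable plaque. Their diameters tend to zero under forward iteration. Since $K$ is connected, the diameter of $M^j(K)=K$ tends to zero, a contradiction.
\end{proof}

\begin{proposition}\label{prop:restriction}
A realizable closed surface with first Betti number at most $3$ is a torus.
\end{proposition}
\begin{proof}
Let $K\subset\T^n$ be such a surface, invariant under $M$. The image of $H_1(K;\R)$ is a rational invariant subspace $W\subset\R^n$ of dimension at most 3. Let $\T_W$ be the corresponding subtorus. The map $K\to\T^n/\T_W$ is trivial on fundamental groups, so it lifts to a map $\psi:K\to\R^n/W$. By uniqueness of lifts, $\psi\circ M-M\circ\psi$ is constant. The compact set $\psi(K)$ is thus invariant under an affine map with hyperbolic linear part, and so it is a point.

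Hence $K$ lies in an invariant coset of $\T_W$. This coset contains a fixed point, since $M-1$ is surjective on $\T_W$. Translating the fixed point to the origin, we can apply Lemma~\ref{lem:small} to $\T_W$.
\end{proof}

\section{Elimination of double points}
\label{sec:elimination}

We return to an arbitrary admissible surface $S$ and to the notation of Section~\ref{sec:twists}. We will show that the Franks semiconjugacy from $S$ to $\R^{2m}/\Lambda$ has no double points when $\nu$ is large.

\subsection{Short paths}

Distances in $\hS$ are Euclidean. The open stars of the vertices of $\hS$ are contractible and cover $\hS$, and the same holds for $X$ and $Y$. By periodicity, there is $\delta>0$ such that every subset of $\hS$, $X$ or $Y$ of diameter at most $4\delta$ lies in an open star. By periodicity and compactness, there is also $\eta>0$ with the following property. If $p,q$ lie in squares $R,R'$ of $\hS$ and $|p-q|<\eta$, then $R\cap R'$ contains a point at distance less than $\delta$ from both $p$ and $q$. Neither constant depends on $\nu$.

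Call a path in $\hS$ \emph{short} if its length is less than $2\delta$. Points $p,q$ as above are joined by a short path consisting of a segment in $R$ and a segment in $R'$. Any two short paths with the same endpoints are homotopic. Here and below, homotopies of paths fix the endpoints.

\begin{lemma}\label{lem:short}
If $|p-q|<\eta$ and $|Tp-Tq|<\eta$, then the image under $T$ of a short path from $p$ to $q$ is homotopic to a short path. The same holds for $T'$.
\end{lemma}
\begin{proof}
Choose horizontal strips $D=\ell\times e$ containing $p$ and $D'=\ell'\times e'$ containing $q$. Strips are simply connected, and $T$ maps horizontal strips to horizontal strips. If $D=D'$, there are short paths from $p$ to $q$ in $D$ and from $Tp$ to $Tq$ in $T(D)$, and we are done.

Suppose that $D\ne D'$. The strips meet by the choice of $\eta$, while different strips over one edge are disjoint. So $e\ne e'$, these edges have a common vertex $v$, and $D\cap D'=(\ell\cap\ell')\times\{v\}$. Compose $T$ with the translation by $(-\nu Pv,0)\in\Lambda$. Then $T$ preserves both strips and fixes their intersection pointwise. Orient $e$ and $e'$ away from $v$. If $x,x',x_+,x'_+$ denote the first coordinates of $p,q,Tp,Tq$, then
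\[
x\le x_+\text{ on }\ell,\qquad x'\le x'_+\text{ on }\ell'.
\]

There is a short path $\sigma$ from $p$ to $q$ that goes straight, within a square of $D$, to a point $(w,v)$, and continues straight within a square of $D'$. Each of the two segments has length less than $\delta$. Likewise there is a short path $\sigma_+$ from $Tp$ to $Tq$ through a point $(w_+,v)$.

We claim that the arcs of $\ell$ and $\ell'$ between $w$ and $w_+$ coincide. If $w<w_+$ on both lines, this is (A3). Otherwise we may assume that $w_+\le w$ on $\ell$. Since $x\le x_+$, the arc of $\ell$ between $x$ and $w$ meets the arc between $x_+$ and $w_+$. Both have length less than $\delta$. So $w$ and $w_+$ lie in one open star of $X$. This star is a tree, and each line meets it in a connected set. The claim follows.

Thus $(w,v)$ and $(w_+,v)$ are joined by an arc in $D\cap D'$. Each of $T(\sigma)$ and $\sigma_+$ is a path in $D$ followed by a path in $D'$, and their transition points are $(w,v)$ and $(w_+,v)$. Sliding the transition point along the arc shows that they are homotopic.
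\end{proof}

Let $\widetilde S$ be the universal cover of $\hS$, with the lifted path metric, and let $G$ be the deck group of $\widetilde S\to\hS$. Fix a lift $\widetilde F$ of $\widehat F$. We say that two sequences in $\widetilde S$, indexed by $\Z$, \emph{shadow} each other if their termwise distance is bounded.

\begin{cor}\label{cor:lift}
Let $\nu$ be sufficiently large. Let $\tilde p,\tilde q\in\widetilde S$ lie over points $p,q\in\hS$ for which $\widehat F^np-\widehat F^nq$ is bounded. Then there is $\gamma\in G$ such that the $\widetilde F$-orbits of $\tilde p$ and $\gamma\tilde q$ shadow each other.
\end{cor}
\begin{proof}
By Proposition~\ref{prop:close}, there are short paths $\sigma_n$ from $\widehat F^np$ to $\widehat F^nq$, and Lemma~\ref{lem:short} applies to every application of $T$ and $T'$ along the two orbits. Hence $\widehat F(\sigma_n)$ is homotopic to $\sigma_{n+1}$ for all $n\in\Z$. Let $\gamma\tilde q$ be the endpoint of the lift of $\sigma_0$ that starts at $\tilde p$. Then $\widetilde F^n\tilde p$ and $\widetilde F^n(\gamma\tilde q)$ are joined by a lift of $\sigma_n$.
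\end{proof}

\subsection{Shadowing}

Let $f$ be a pseudo-Anosov map isotopic to $F$. Lifting the isotopy, we obtain maps $\hat f$ of $\hS$ and $\tilde f$ of $\widetilde S$ with
\begin{equation}\label{eq:equivariant}
\hat f(p+\lambda)=\hat f(p)+M\lambda\quad(\lambda\in\Lambda),\qquad
\tilde f\gamma\tilde f^{-1}=\widetilde F\gamma\widetilde F^{-1}\quad(\gamma\in G).
\end{equation}
Handel's theorem \cite[Theorem 1]{Handel} makes two assertions about a pseudo-Anosov map of a closed surface and a homeomorphism homotopic to it:
\begin{itemize}
\item[(H1)] the $\tilde f$-orbits of two distinct points never shadow each other;
\item[(H2)] every $\tilde f$-orbit is shadowed by an $\widetilde F$-orbit.
\end{itemize}
Both are unchanged by passing to a finite cover of the surface or to a power of the maps, so orientability plays no role.

\begin{proposition}\label{prop:embedding}
Let $S$ be admissible, let $\nu$ be sufficiently large and let $f$ be a pseudo-Anosov map isotopic to $F$. Then there is an embedding $h:S\to\R^{2m}/\Lambda$ with $h\circ f=M\circ h$.
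\end{proposition}
\begin{proof}
We first recall the construction of Franks \cite{Franks70}. By Proposition~\ref{prop:close}, $M$ is hyperbolic. Write $z=z^u+z^s$ for the decomposition of a vector into its unstable and stable parts. By \eqref{eq:equivariant}, the function $\hat f(p)-Mp$ is $\Lambda$-periodic, hence bounded. So the limits in
\[
\hat h(p)=\lim_{n\to\infty}M^{-n}(\hat f^np)^u+\lim_{n\to\infty}M^n(\hat f^{-n}p)^s
\]
converge uniformly. The map $\hat h:\hS\to\R^{2m}$ is continuous, commutes with $\Lambda$, has bounded distance from the inclusion and satisfies $\hat h\circ\hat f=M\circ\hat h$.

Suppose that $\hat h(p)=\hat h(q)$. Then $\hat f^np-\hat f^nq$ is bounded. Choose lifts $\tilde p,\tilde q$. By (H2), their $\tilde f$-orbits are shadowed by the $\widetilde F$-orbits of some points $\tilde p',\tilde q'$. The projections of these two $\widetilde F$-orbits to $\hS$ have bounded difference. By Corollary~\ref{cor:lift}, there is $\gamma\in G$ such that the $\widetilde F$-orbits of $\tilde p'$ and $\gamma\tilde q'$ shadow each other. By \eqref{eq:equivariant}, the $\widetilde F$-orbit of $\gamma\tilde q'$ shadows the $\tilde f$-orbit of $\gamma\tilde q$. Hence the $\tilde f$-orbits of $\tilde p$ and $\gamma\tilde q$ shadow each other. Now (H1) gives $\tilde p=\gamma\tilde q$, that is, $p=q$.

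So $\hat h$ is injective. Since it commutes with $\Lambda$, the induced map $h:S\to\R^{2m}/\Lambda$ is injective too. As $S$ is compact, $h$ is an embedding.
\end{proof}

\subsection{Invariant manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:nonor} and Corollary~\ref{cor:surfaces}]
Every integer $g\ge5$ has one of the forms $2d+4$, $4d+3$ or $4k+5$, with $d\ge1$ and $k\ge0$. By Propositions~\ref{prop:first} and~\ref{prop:second}, every $N_g$ with $g\ge5$ and every orientable surface of genus at least 2 is homeomorphic to an admissible surface with $m=2$. These are exactly the closed surfaces with first Betti number at least 4. Propositions~\ref{prop:pA}, \ref{prop:close} and~\ref{prop:embedding} give $f$, $M$ and $h$ on the torus $\R^4/\Lambda\cong\T^4$. The nonexistence statements are Proposition~\ref{prop:restriction} and Lemma~\ref{lem:small}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonasph}]
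Apply Proposition~\ref{prop:embedding} to the surface $\Sigma$ of Proposition~\ref{prop:cycle}, with $\nu$ large and even and with $f=F$. The map $h\times\dots\times h$ embeds $\Sigma^{r+1}$ in a torus of dimension $6r+6$, and it conjugates $F\times\dots\times F$ to a restriction of the hyperbolic automorphism $M\times\dots\times M$. By Proposition~\ref{prop:fiber}, the image of $V_r$ is invariant and has the required fundamental group. The fundamental group of a closed aspherical manifold has type $F_n$ for every $n$, so $V_r$ is not aspherical.
\end{proof}

\end{document}
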